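\documentclass[12pt,a4paper]{article}
\usepackage{a4wide,amsmath,amsfonts,amssymb,amsthm}

\newcommand\Z{{\mathbb Z}}
\newcommand\ZZ{{\hat{\mathbb Z}}}
\newcommand\Q{{\mathbb Q}}
\newcommand\R{{\mathbb R}}
\newcommand\C{{\mathbb C}}
\newcommand\GG{\Gamma}
\newcommand\hGG{\hat{\Gamma}}
\newcommand\hP{\hat{\Pi}}
\newcommand\Ld{\Lambda}
\newcommand\bG{\mathbf{G}}
\newcommand\bL{\mathbf{L}}
\newcommand\bP{\mathbf{P}}
\newcommand\bU{\mathbf{U}}
\newcommand\tL{\tilde{\mathbf{L}}}
\newcommand\tP{\tilde{\mathbf{P}}}
\newcommand\Sp{\operatorname{Sp}}
\newcommand\SL{\operatorname{SL}}
\newcommand\GL{\operatorname{GL}}
\newcommand\SO{\operatorname{SO}}
\newcommand\Spin{\operatorname{Spin}}
\newcommand\aut{\operatorname{Aut}}
\newcommand\out{\operatorname{Out}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\ra{\rightarrow}
\newcommand\ssm{\smallsetminus}
\def\co{\colon\thinspace}

\newtheorem{theorem}{Theorem}[section]
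\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The congruence subgroup property for the\\ Prym levels of the Teichm\"uller modular group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\GG_{g,n}$, for $2g-2+n>0$, be the Teichm\"uller modular group of a surface of genus $g$
with $n$ punctures. A Galois cover $S_\phi$ of this surface, with finite group $G$ and possibly
branched at the punctures, determines the {\it Prym representation} of a finite index subgroup of
$\GG_{g,n+1}$ in the arithmetic group $\Ld_\phi=\Sp(H_1(S_\phi,\Z))^G$.

For $g\geq 3$ and all sufficiently deep covers, $\Ld_\phi$ has infinite congruence kernel.
The inverse images of its non-congruence subgroups are then natural candidates for
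counterexamples to the congruence subgroup property of the Teichm\"uller group. We prove that
none of them is a counterexample: in every genus and for every cover, the inverse image of any finite
index subgroup of $\Ld_\phi$ is a congruence subgroup. If the Prym representation has arithmetic
image, the same holds for all finite index subgroups which contain the kernel of the action on
one of the virtually nilpotent quotients of the surface group associated with the cover.
The full congruence subgroup problem remains open for $g\geq 3$.
\end{abstract}

\section{Introduction}\label{intro}

Let $S_g$ be a closed oriented surface of genus $g$ and, for $2g-2+n>0$, put
$S_{g,n}=S_g\ssm\{P_1,\ldots,P_n\}$. We write $\Pi_{g,n}$ for its fundamental group, based at one more
point $P_{n+1}$, and $\GG_{g,n}$ for its Teichm\"uller modular group, that is, the group of
orientation preserving mapping classes which fix each puncture.

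Finite index subgroups of $\GG_{g,n}$ are called {\it levels}. A level is a {\it congruence level} if,
for some characteristic subgroup $\Pi^\lambda$ of finite index in $\Pi_{g,n}$, it contains the kernel of
$$\GG_{g,n}\longrightarrow\out(\Pi_{g,n}/\Pi^\lambda).$$
Ivanov conjectured that all levels are congruence levels \cite{Ivanov}. In geometric terms, every finite
\'etale cover of the moduli stack ${\cal M}_{g,n}$ should be dominated by a moduli space of
covers of curves.

The conjecture was proved in genus $0$ by Diaz, Donagi and Harbater \cite{DDH}, in genus $1$ by Asada
\cite{Asada} and in genus $2$ by Boggi \cite{Boggi} (for $n=0$, one also needs
Theorem~\ref{comparison} below). These proofs all rest on the fact that a curve of genus at most $2$ is
rational or a double cover of the line. For $g\geq 3$, the conjecture is open. It was deduced in
\cite{Wilton} from the residual finiteness of all hyperbolic groups, but a counterexample to that
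hypothesis has since been given in \cite{OpenAI}. A class of levels for which the answer is known in
every genus consists of those which contain a term of the Johnson filtration. This was shown by
Klukowski \cite{Klukowski} (see also \cite{BL}) and comes down to the congruence subgroup property
of $\Sp_{2g}(\Z)$.

The symplectic group is only the first of a large family of arithmetic groups attached to the
Teichm\"uller group. Let $\phi\co\Pi_{g,n}\ra G$ be an epimorphism onto a finite group and let
$S_\phi\ra S_g$ be the corresponding branched cover of closed surfaces. The group $\GG_{g,n+1}$ acts on
$\Pi_{g,n}$ and the stabilizer $\GG_\phi$ of $\phi$ has a {\it Prym representation}:
$$\rho_\phi\co\GG_\phi\longrightarrow\Ld_\phi:=\Sp(H_1(S_\phi,\Z))^G.$$
By the work of Looijenga \cite{L1,L2} and of Grunewald, Larsen, Lubotzky and Malestein \cite{GLLM}, these
representations very often have arithmetic image. We call {\it Prym level} the inverse image under
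$\rho_\phi$ of a finite index subgroup of $\Ld_\phi$. The period map sends the moduli space of $G$-covers
to a Shimura variety, and Prym levels correspond to the pull-backs of the finite \'etale covers of that
variety.

The argument which works for $\Sp_{2g}(\Z)$ breaks down here. If $G$ has an irreducible representation of
quaternionic type, then $\Ld_\phi$ has a factor which is an orthogonal group. This is not simply
connected and, as a result, $\Ld_\phi$ has infinite congruence kernel
(Corollary~\ref{infinite}). That happens as soon as $G$ maps onto the quaternion group, hence for all
sufficiently deep covers. When the image of $\rho_\phi$ is arithmetic, one gets in this way explicit levels,
defined by spin groups over finite fields, which cannot be detected on $H_1(S_\phi,\Z/m)$ for any $m$.

Our main result, Theorem~\ref{main}, is that {\it every Prym level is a congruence level}.
There is no restriction on the genus, the group or the branching, and no assumption on the image of
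$\rho_\phi$. When that image is arithmetic, we deduce that all levels which contain the kernel of the action on
$\Pi_{g,n}/K^{[k]}$ are congruence levels, where $K^{[k]}$ is a term of the lower central series of
$K=\ker\phi$ (Corollary~\ref{nilpotent}). For $G=\{1\}$, this is Klukowski's result.

This falls short of Ivanov's conjecture, which we neither prove nor disprove in any genus $g\geq 3$. What
we show is that the failure of the congruence subgroup property for the groups $\Ld_\phi$ does not
pass to the Teichm\"uller group.

For the proof, we add branch points so that the new cover agrees with the given one over one subsurface
of genus $g$ and is trivial over another. The congruence kernel is supported on both subsurfaces, and on
the second it acts through $\Sp_{2g}(\Z)$. The idea of comparing two sections of a forgetful map goes back
to \cite{DDH} and \cite{Asada}. The statement on supports (Proposition~\ref{support}) is a variant of a
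theorem of Kent \cite{Kent}. The use of branch points to remove the monodromy along the handles is
familiar from the theory of Hurwitz spaces (see, for instance, \cite{GHS}).

\section{The congruence kernel of $\GG_{g,n}$}\label{kernel}

A hat denotes profinite completion. The {\it congruence kernel} of $\GG_{g,n}$ is:
$$C_{g,n}:=\ker\bigl(\hGG_{g,n}\ra\out(\hP_{g,n})\bigr).$$
By compactness, a level is a congruence level if and only if its closure in $\hGG_{g,n}$ contains
$C_{g,n}$. The following result is due to Matsumoto \cite{Matsumoto} for $n\geq 1$ and to Hoshi and
Mochizuki \cite{HM} and, independently, Boggi for $n=0$ (see also \S 2 of \cite{Boggi} and \cite{Kent}).

\begin{theorem}\label{comparison}
For $2g-2+n>0$, the group $C_{g,n+1}$ is the kernel of the natural representation
$\hGG_{g,n+1}\ra\aut(\hP_{g,n})$, and forgetting a puncture induces an isomorphism
$C_{g,n+1}\cong C_{g,n}$.
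\end{theorem}

\begin{definition}
A {\it full subsurface} of $S_{g,m}$ is a subsurface $\Sigma=S_{g,m}\ssm D$, where $D$ is the interior
of a closed disc in $S_g$ which contains at least one puncture and has none on its boundary. We denote by
$\GG(\Sigma)$ the group of mapping classes of $\Sigma$ which fix the boundary pointwise and each puncture.
Extension by the identity defines a homomorphism $\GG(\Sigma)\ra\GG_{g,m}$.
\end{definition}

The congruence kernel is supported on all full subsurfaces at once:

\begin{proposition}\label{support}
Let $g\geq 1$, let $\Sigma$ be a full subsurface of $S_{g,m}$ and let $\ast\in\partial\Sigma$.
Every $c\in C_{g,m}$ is the image of an element $c_\Sigma\in\hGG(\Sigma)$ which acts trivially on
$\hat\pi_1(\Sigma,\ast)$.
\end{proposition}

\begin{proof}
Fill in all the punctures of $D$ but one. We get a surface $S_{g,r}$ which deformation retracts onto
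$\Sigma$, and the composition $\GG(\Sigma)\ra\GG_{g,m}\ra\GG_{g,r}$ is surjective. Let $\bar c\in C_{g,r}$
be the image of $c$ and let $c_\Sigma\in\hGG(\Sigma)$ be a lift of $\bar c$.

Then $c_\Sigma$ acts on $\hat\pi_1(\Sigma,\ast)$ as an inner automorphism and fixes the boundary loop
$\delta$. The centralizer of $\delta$ in $\hat\pi_1(\Sigma,\ast)$ is $\delta^{\ZZ}$ (Lemma~2.1.2 in
\cite{Nakamura}). The Dehn twist about $\partial\Sigma$ acts as conjugation by $\delta^{\pm1}$ and is
trivial in $\GG_{g,r}$. After multiplying $c_\Sigma$ by a profinite power of this twist, we may therefore
assume that $c_\Sigma$ acts trivially on $\hat\pi_1(\Sigma,\ast)$.

The group $\pi_1(S_{g,m},\ast)$ is generated by $\pi_1(\Sigma,\ast)$ and by loops in the closure of $D$, which
$\GG(\Sigma)$ fixes. So the image of $c_\Sigma$ in $\hGG_{g,m}$ belongs to $C_{g,m}$. Like $c$, it maps
to $\bar c$. By Theorem~\ref{comparison}, it is equal to $c$.
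\end{proof}

\section{The arithmetic group of a Galois cover}\label{arithmetic}

In this section, we assume $g\geq 3$. Let $\phi\co\Pi_{g,n}\ra G$ be an epimorphism onto a finite group, put
$H_\phi=H_1(S_\phi,\Q)$ and let $\bL_\phi$ be the centralizer of $G$ in the algebraic $\Q$-group
$\Sp(H_\phi)$. Thus $\Ld_\phi$ is an arithmetic subgroup of $\bL_\phi$. We denote by $\bL^1_\phi$ the derived
group of the identity component of $\bL_\phi$ and by $\tL_\phi\ra\bL_\phi^1$ its simply connected cover.
For general facts on arithmetic groups we refer to \cite{PlR}, and for the structure of $\bL_\phi$ to
\S\S 1--2 of \cite{L2}.

For an irreducible complex character $\chi$ of $G$, let $p_\chi$ be its multiplicity in the space of
holomorphic differentials of $S_\phi$, for some invariant complex structure. Its multiplicity in
$H_\phi\otimes\C$ is $m_\chi=p_\chi+p_{\bar\chi}$, and the Chevalley--Weil formula gives:
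\begin{equation}\label{CW}
p_\chi\geq (g-1)\chi(1)\geq 2\chi(1).
\end{equation}
Over $\R$, the groups $\bL_\phi$ and $\tL_\phi$ are products, indexed by the sets $\{\chi,\bar\chi\}$, with
the following factors:
\begin{equation}\label{table}
\begin{array}{l|ccc}
 & \bL_\phi(\R) & \bL_\phi(\C) & \tL_\phi(\C)\\ \hline
\chi\mbox{ real type} & \Sp_{m_\chi}(\R) & \Sp_{m_\chi} & \Sp_{m_\chi}\\
\chi\mbox{ complex type} & \operatorname{U}(p_\chi,p_{\bar\chi}) & \GL_{m_\chi} & \SL_{m_\chi}\\
\chi\mbox{ quaternionic type} & \SO^\ast(m_\chi) & \operatorname{O}_{m_\chi} & \Spin_{m_\chi}
\end{array}
\end{equation}
In the last case, $\chi(1)\geq 2$ and so $m_\chi\geq 8$.

The quotient $\bL_\phi/\bL_\phi^1$ has a compact group of real points, so its arithmetic subgroups are finite.
Hence $\Ld_\phi\cap\bL_\phi^1$ has finite index in $\Ld_\phi$. Since isogenies preserve arithmetic
subgroups, the image of any arithmetic subgroup of $\tL_\phi$ is commensurable with $\Ld_\phi$.

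We need the following case of the solution of the classical congruence subgroup problem. The centrality of
the congruence kernel of isotropic groups is proved in \cite{Rag}, and the metaplectic kernel is computed
in \cite{PRag} and \cite{PRap}.

\begin{theorem}[Raghunathan, Prasad, Rapinchuk]\label{classical}
Let $\bG$ be an absolutely almost simple, simply connected, isotropic group of classical type over a number
field $F$. Suppose that, for some real place $v$, the Lie group $\bG(F_v)$ has real rank at least $2$ and is
not topologically simply connected. Then every arithmetic subgroup of $\bG(F)$ contains a congruence subgroup.
\end{theorem}

\begin{proposition}\label{sc}
Every arithmetic subgroup of $\tL_\phi(\Q)$ contains a congruence subgroup.
\end{proposition}

\begin{proof}
The group $\tL_\phi$ is a product of groups $\operatorname{Res}_{F/\Q}\bG$. Here $F$ is totally real and $\bG$ is
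the simply connected group attached to a non-degenerate skew-hermitian space $M$ over a division algebra $B$ with
positive involution. We check that Theorem~\ref{classical} applies to $\bG$.

By (\ref{CW}) and (\ref{table}), the group $\bG$ is absolutely almost simple and, at every real place, it is
of hermitian type and of rank at least $2$. In particular, its groups of real points have infinite
fundamental group. It remains to show that $M$ is isotropic.

Let $\chi$ be a character belonging to this factor. The degree $d$ of $B$ over its center is the Schur index
of $\chi$, which divides $\chi(1)$. So $p_\chi,p_{\bar\chi}\geq 2d$ and $\dim_B M=m_\chi/d\geq 4$.
The variety of isotropic $B$-lines of $M$ is then a projective homogeneous space under $\bG$. Such varieties
satisfy the Hasse principle \cite{Harder}, so we may work over a completion $F_v$.

If the involution is of the second kind and $v$ splits in the center of $B$, an isotropic line exists as soon
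as $\dim_B M\geq 2$. Otherwise, Morita equivalence reduces the claim to one of the following standard facts
(see Chapters 6 and 10 of \cite{Scharlau}):
\begin{itemize}
\item an alternating form of dimension $m_\chi\geq 4d$ has Witt index at least $d$;
\item a $p$-adic quadratic form of dimension $m_\chi\geq 8$ has Witt index at least $2=d$;
\item a hermitian form of dimension $m_\chi\geq 4d$ over a quadratic extension of a $p$-adic field has Witt index
at least $(m_\chi-2)/2\geq d$;
\item a complex hermitian form of signature $(p,q)$, with $p,q\geq 2d$, has Witt index at least $d$;
\item hermitian and skew-hermitian forms of dimension at least $4$ over a $p$-adic quaternion division algebra are
isotropic, and so are skew-hermitian forms of dimension at least $2$ over the Hamilton quaternions.\qedhere
\end{itemize}
\end{proof}

The group $\Ld_\phi$ behaves differently, by the usual argument for groups which are not simply connected
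\cite{Serre}:

\begin{corollary}\label{infinite}
If $G$ has an irreducible character of quaternionic type, then the kernel of the representation
$\hat\Ld_\phi\ra\GL(H_1(S_\phi,\ZZ))$ is infinite.
\end{corollary}

\begin{proof}
A small enough congruence subgroup $\Delta$ of $\tL_\phi(\Q)$ maps isomorphically onto a finite index subgroup of
$\Ld_\phi$, so $\hat\Delta$ is open in $\hat\Ld_\phi$. By Proposition~\ref{sc} and strong approximation,
$\hat\Delta$ is also a compact open subgroup of the group of finite adelic points of $\tL_\phi$. Let
$\epsilon\neq 1$ be the element of $\tL_\phi(\Q)$ which is $-1$ in every spin factor and $1$ in the other factors.
For almost all primes $p$, the group $\hat\Delta$ contains the adelic point which is $\epsilon$ at $p$ and $1$
elsewhere. All these points act trivially on homology.
\end{proof}

The next proposition shows that this kernel survives when the cover is enlarged. Let $\phi'\co\Pi_{g,n'}\ra G$ be
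a second epimorphism. Suppose given a $G$-submodule $W$ of $H_{\phi'}$ and a surjective $G$-map $W\ra H_\phi$ which
respects the intersection forms. Its kernel is necessarily the radical $R=W\cap W^\perp$. Let $\bP$ be the subgroup
of $\bL_{\phi'}$ which fixes $W^\perp$ pointwise. It preserves $W$ and $R$, whence a homomorphism
$r\co\bP\ra\bL_\phi$.

\begin{proposition}\label{descent}
For every finite index subgroup $\Ld$ of $\Ld_\phi$, there is a finite index subgroup $\Ld'$ of $\Ld_{\phi'}$ such
that $r(\Ld'\cap\bP)\subseteq\Ld$.
\end{proposition}

\begin{proof}
The group $\bP$ acts trivially on $R$ and on $H_{\phi'}/W$, which is dual to $W^\perp$. So $\bU=\ker r$ is unipotent.
Choose a $G$-invariant complement $H_0$ of $R$ in $W$. It is isometric to $H_\phi$ and $W^\perp\subseteq H_0^\perp$.
Extension by the identity on $H_0^\perp$ then gives a section of $r$, so that $\bP=\bU\rtimes\bL_\phi$. The subgroup
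$\bP^1=\bU\rtimes\bL^1_\phi$ is contained in $\bL^1_{\phi'}$. Let $\tP$ be its full inverse image in $\tL_{\phi'}$.

By (\ref{CW}), every irreducible character of $G$ occurs in $H_\phi$. Over $\C$, the inclusion
$\bL^1_\phi\subseteq\bL^1_{\phi'}$ is thus a product of standard inclusions:
$$\Sp_a\subseteq\Sp_b,\qquad \SL_a\subseteq\SL_b,\qquad \SO_a\subseteq\SO_b,$$
with $a\geq 8$ in the last case. The inverse image of $\SO_a$ in $\Spin_b$ is $\Spin_a$. Therefore, the inverse
image of $\bL^1_\phi$ in $\tL_{\phi'}$ is $\tL_\phi$. It follows that $\tP$ is connected and is the semidirect product
of its unipotent radical and $\tL_\phi$. The projection $\tilde r\co\tP\ra\tL_\phi$ is defined over $\Q$ and lifts $r$.

By Proposition~\ref{sc}, some congruence subgroup $\Delta$ of $\tL_\phi(\Q)$ maps into $\Ld$. Homomorphisms of
algebraic $\Q$-groups are continuous for the congruence topologies, and a closed subgroup carries the induced
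topology. So there is a congruence subgroup $\Delta'$ of $\tL_{\phi'}(\Q)$ such that:
$$\tilde r(\Delta'\cap\tP)\subseteq\Delta.$$
Let $\Ld'$ be the image of $\Delta'$ in $\bL_{\phi'}(\Q)$. After shrinking $\Delta'$, it is a finite index subgroup of
$\Ld_{\phi'}$. We may also assume that $\Ld'\cap\bP\subseteq\bP^1$, because the congruence topology on the rational
points of $\bP/\bP^1=\bL_\phi/\bL^1_\phi$ is discrete.

An element $u\in\Ld'\cap\bP$ is now the image of some $\tilde u\in\Delta'\cap\tP$. So $r(u)$ is the image of
$\tilde r(\tilde u)\in\Delta$ and belongs to $\Ld$.
\end{proof}

\section{Prym levels}\label{prym}

Let $2g-2+n>0$, let $\phi\co\Pi_{g,n}\ra G$ be an epimorphism onto a finite group and write $x=P_{n+1}$ for the base
point. An element of $\GG_{g,n+1}$ belongs to $\GG_\phi$ if and only if it has a $G$-equivariant lift to $S_\phi$
which fixes the fiber over $x$ pointwise. This lift is unique up to isotopy and $\rho_\phi$ is its action on homology.

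By Theorem~\ref{comparison}, the group $C_{g,n+1}$ acts trivially on $\hP_{g,n}$. It is therefore contained in
$\hGG_\phi$, on which the homomorphism $\hat\rho_\phi\co\hGG_\phi\ra\hat\Ld_\phi$ is defined. The target is the full
profinite completion of $\Ld_\phi$.

\begin{theorem}\label{main}
For $2g-2+n>0$ and every finite quotient $\phi\co\Pi_{g,n}\ra G$, the homomorphism $\hat\rho_\phi$ is trivial on
$C_{g,n+1}$. Equivalently, $\rho_\phi^{-1}(\Ld)$ is a congruence level of $\GG_{g,n+1}$ for every finite index subgroup
$\Ld$ of $\Sp(H_1(S_\phi,\Z))^G$.
\end{theorem}

\begin{proof}
For $g\leq 2$, the group $C_{g,n+1}$ is trivial, by \cite{DDH}, \cite{Asada} and \cite{Boggi}. Let then $g\geq 3$. We
construct a cover $S_{\phi'}$ with more branch points, prove the theorem for $\phi'$ and then descend to $\phi$.

Choose simple loops $\gamma_1,\ldots,\gamma_{2g}$ in $S_{g,n}$, based at $x$ and otherwise disjoint, whose complement in
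$S_g$ is a disc. Let $D$ be a small open disc around $x$ which meets these loops in $4g$ radii and whose closure contains
none of $P_1,\ldots,P_n$. Choose short disjoint closed arcs $\alpha_1,\ldots,\alpha_{2g}$ in $D\ssm\{x\}$ such that
$\alpha_i$ crosses the initial radius of $\gamma_i$ once and has no other point in common with the loops.

The cover $S_\phi$ is trivial over $D$. Cut it open along the lifts of $\alpha_i$ and glue the sides back together
$G$-equivariantly. In this way, we can make the lift of $\gamma_i$ from a given point above $x$ pass to any sheet we like when
it crosses $\alpha_i$. So there is a gluing for which this lift is closed. By equivariance, all lifts of $\gamma_i$ are
then closed. Since $\gamma_i$ meets no other arc, the choices for different $i$ are independent.

The result is a $G$-cover of $S_g$, branched at most over $P_1,\ldots,P_n$ and the $4g$ end points of the arcs. It is
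connected, because its restriction to $S_g\ssm D$ is. Hence it is the cover $S_{\phi'}$ defined by an epimorphism
$\phi'\co\Pi_{g,n+4g}\ra G$, with base point $x$.

Put $m=n+4g+1$ and let $S_{g,m}$ be the complement in $S_g$ of $P_1,\ldots,P_n$, of $x$ and of the end points of the arcs.
It has two distinguished full subsurfaces:
\begin{itemize}
\item the complement $\Sigma$ of $D$, over which $S_{\phi'}$ coincides with $S_\phi$;
\item the surface $\Sigma_0=T\ssm\{x\}$, where $T$ is a thin closed regular neighborhood of
$\gamma_1\cup\ldots\cup\gamma_{2g}$. The cover $S_{\phi'}$ is trivial over $T$.
\end{itemize}

\begin{lemma}\label{trivial}
The homomorphism $\hat\rho_{\phi'}\co\hGG_{\phi'}\ra\hat\Ld_{\phi'}$ is trivial on $C_{g,m}$.
\end{lemma}

\begin{proof}
The inverse image of $T$ in $S_{\phi'}$ is $T\times G$. An element $f\in\GG(\Sigma_0)$ lifts to the map which is
$f\times\mathrm{id}$ on $T\times G$ and the identity elsewhere. This lift is equivariant and fixes the fiber over $x$. So
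$\GG(\Sigma_0)$ maps to $\GG_{\phi'}$.

Each copy of $T$ has a single boundary component. Thus $H_1(T,\Z)\otimes\Z[G]$ is an orthogonal direct summand of
$H_1(S_{\phi'},\Z)$, and its complement is represented by cycles disjoint from $T\times G$. It follows that the restriction
of $\rho_{\phi'}$ to $\GG(\Sigma_0)$ factors as:
$$\GG(\Sigma_0)\longrightarrow\Sp(H_1(T,\Z))=\Sp_{2g}(\Z)\longrightarrow\Ld_{\phi'}.$$

By Proposition~\ref{support}, any $c\in C_{g,m}$ is the image of an element $c_{\Sigma_0}\in\hGG(\Sigma_0)$ which acts
trivially on $H_1(T,\ZZ)$. For $g\geq 2$, the profinite completion of $\Sp_{2g}(\Z)$ is $\Sp_{2g}(\ZZ)$, by \cite{BMS}. So
$c_{\Sigma_0}$ has trivial image in this completion and $\hat\rho_{\phi'}(c)=1$.
\end{proof}

Let $\Sigma_\phi$ be the inverse image of $S_g\ssm D$ in $S_\phi$. It is a compact subsurface of both $S_\phi$ and
$S_{\phi'}$. Let $W$ be the image of $H_1(\Sigma_\phi,\Q)$ in $H_{\phi'}$. The map $H_1(\Sigma_\phi,\Q)\ra H_\phi$ is onto and
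its kernel is the radical of the intersection form. This radical contains the kernel of $H_1(\Sigma_\phi,\Q)\ra W$. We get a
surjective $G$-map $W\ra H_\phi$ which respects the intersection forms, and so a homomorphism $r\co\bP\ra\bL_\phi$ as in
Proposition~\ref{descent}. Let $\GG(\Sigma)_\phi$ be the inverse image of $\GG_\phi$ under $\GG(\Sigma)\ra\GG_{g,n+1}$.

\begin{lemma}\label{compatible}
Every $f\in\GG(\Sigma)_\phi$ maps to $\GG_{\phi'}$ and satisfies $\rho_{\phi'}(f)\in\bP$ and
$r(\rho_{\phi'}(f))=\rho_\phi(f)$.
\end{lemma}

\begin{proof}
The lift of $f$ to $S_\phi$ fixes the fiber over $x$, so it is the identity over $D$. Its restriction to $\Sigma_\phi$,
extended by the identity, is an equivariant lift of $f$ to $S_{\phi'}$ which fixes the fiber over $x$. Hence $f$ maps to
$\GG_{\phi'}$.

This lift is supported on $\Sigma_\phi$ and so changes each class of $H_{\phi'}$ by an element of $W$. Being symplectic, it
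fixes $W^\perp$ pointwise. The last identity holds because the two lifts agree on $\Sigma_\phi$.
\end{proof}

Let now $\Ld$ be a finite index subgroup of $\Ld_\phi$ and choose $\Ld'$ as in Proposition~\ref{descent}. The group
$$\Theta=\{f\in\GG(\Sigma)_\phi\mid\rho_{\phi'}(f)\in\Ld'\}$$
has finite index in $\GG(\Sigma)$ and, by Lemma~\ref{compatible}, it maps into $\rho_\phi^{-1}(\Ld)$.

Let $c\in C_{g,n+1}$. By Theorem~\ref{comparison}, it lifts to some $c'\in C_{g,m}$ and, by Proposition~\ref{support},
$c'$ lifts to some $c_\Sigma\in\hGG(\Sigma)$. Since $c\in\hGG_\phi$, the element $c_\Sigma$ lies in the closure of
$\GG(\Sigma)_\phi$. Since $\hat\rho_{\phi'}(c')=1$, by Lemma~\ref{trivial}, it lies in the closure of $\Theta$. Therefore
$c$ lies in the closure of $\rho_\phi^{-1}(\Ld)$, which proves Theorem~\ref{main}.
\end{proof}

Put $K=\ker\phi$ and let $K^{[1]}=K$ and $K^{[k+1]}=[K,K^{[k]}]$ be the terms of its lower central series.

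\begin{corollary}\label{nilpotent}
Suppose that $\rho_\phi(\GG_\phi)$ has finite index in $\Ld_\phi$. Then every level of $\GG_{g,n+1}$ which, for some $k$,
contains the kernel of $\GG_\phi\ra\aut(\Pi_{g,n}/K^{[k]})$ is a congruence level. In particular, this holds for every
level which contains the kernel of $\rho_\phi$.
\end{corollary}

\begin{proof}
We may assume $k\geq 2$. Put $E=\Pi_{g,n}/K^{[k]}$ and $N=K/K^{[k]}$. The group $E$ is virtually polycyclic, so profinite
completion is exact on its subquotients. Let $I$ be the kernel of $K/K^{[2]}\ra H_1(S_\phi,\Z)$. It is generated by the loops
around the punctures, so $\GG_\phi$ acts on it through a finite group. Since $C_{g,n+1}$ acts trivially on $I\otimes\ZZ$, the
kernel $\GG'$ of this action is a congruence level. Let $A$ be the image of $\GG'$ in $\aut(E)$. It is enough to show that the
image $a\in\hat A$ of any element of $C_{g,n+1}$ is trivial. We know that $a$ acts trivially on $\hat E$.

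Let $N_2$ be the inverse image of $I$ in $N$ and let $N_{j+1}=K^{[j]}/K^{[k]}$, for $2\leq j\leq k$. Then
$N\supseteq N_2\supseteq\ldots\supseteq N_{k+1}=\{1\}$ is a central series. Let $A_j$ be the subgroup of $A$ acting
trivially on $N/N_j$, for $2\leq j\leq k+1$, and put $A_{k+2}=\{1\}$. By hypothesis, $A/A_2$ has finite index in
$\Ld_\phi$, so its completion embeds in $\hat\Ld_\phi$. By Theorem~\ref{main}, the element $a$ lies in the closure of $A_2$.

For $2\leq j\leq k$, the group $A_j$ acts trivially on $N_j/N_{j+1}$. The map sending $u$ to the function
$y\mapsto u(y)y^{-1}$ then defines embeddings:
$$A_j/A_{j+1}\hookrightarrow\Hom(N,N_j/N_{j+1}),\qquad A_{k+1}\hookrightarrow\operatorname{Maps}(G,Z(N)),$$
where $Z(N)$ is the center of $N$. These are homomorphisms of finitely generated abelian groups, so they remain
injective after completion. Hence, for $2\leq j\leq k+1$, an element in the closure of $A_j$ which acts trivially on $\hat E$
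lies in the closure of $A_{j+1}$. By induction, $a=1$.
\end{proof}

By Theorem~1.1 in \cite{L2}, the hypothesis of Corollary~\ref{nilpotent} holds whenever the cover is trivial over a compact
subsurface of genus $2$ with connected boundary.

For an example, let $g\geq 4$ and $n=0$, let $a_1,b_1,\ldots,a_g,b_g$ be standard generators of the surface group and let $G$ be
the quaternion group of order $8$. Define $\phi$ by sending $a_1$ and $a_2$ to generators of $G$ and the other generators to
$1$. The image of $\rho_\phi$ is arithmetic and $\tL_\phi$ has a factor which is a form of $\Spin_{4g-4}$. By
Corollary~\ref{infinite}, there are Prym levels which contain the kernel of the action on $H_1(S_\phi,\Z/m)$ for no
$m\geq 1$. By Theorem~\ref{main}, they are congruence levels all the same.

\begin{remark}
The base point only serves to single out a lift of each mapping class. The map $C_{g,n+1}\ra C_{g,n}$ is onto, so the
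image in $\GG_{g,n}$ of a congruence level is a congruence level. Theorem~\ref{main} therefore holds as well for the
stabilizer in $\GG_{g,n}$ of the conjugacy class of $\phi$ and its representation in the quotient of $\Ld_\phi$ by the image
of the center of $G$. This includes the case of closed surfaces.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Asada} M.~Asada. {\it The faithfulness of the monodromy representations associated with certain families of
algebraic curves}. J. Pure Appl. Algebra {\bf 159} (2001), 123--147.

\bibitem{BMS} H.~Bass, J.~Milnor, J.-P.~Serre. {\it Solution of the congruence subgroup problem for $\SL_n$ $(n\geq 3)$ and
$\Sp_{2n}$ $(n\geq 2)$}. Publ. Math. IH\'ES {\bf 33} (1967), 59--137.

\bibitem{BL} D.~E.-C.~Ben-Ezra, A.~Lubotzky. {\it The congruence subgroup problem for finitely generated nilpotent groups}.
J. Group Theory {\bf 25} (2022), 411--432.

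\bibitem{Boggi} M.~Boggi. {\it The congruence subgroup property for the hyperelliptic modular group: the open surface case}.
Hiroshima Math. J. {\bf 39} (2009), 351--362.

\bibitem{DDH} S.~Diaz, R.~Donagi, D.~Harbater. {\it Every curve is a Hurwitz space}. Duke Math. J. {\bf 59} (1989), 737--746.

\bibitem{GHS} T.~Graber, J.~Harris, J.~Starr. {\it A note on Hurwitz schemes of covers of a positive genus curve}.
arXiv:math/0205056.

\bibitem{GLLM} F.~Grunewald, M.~Larsen, A.~Lubotzky, J.~Malestein. {\it Arithmetic quotients of the mapping class group}.
Geom. Funct. Anal. {\bf 25} (2015), 1493--1542.

\bibitem{Harder} G.~Harder. {\it Bericht \"uber neuere Resultate der Galoiskohomologie halbeinfacher Gruppen}.
Jber. Deutsch. Math.-Verein. {\bf 70} (1967/68), 182--216.

\bibitem{HM} Y.~Hoshi, S.~Mochizuki. {\it On the combinatorial anabelian geometry of nodally nondegenerate outer
representations}. Hiroshima Math. J. {\bf 41} (2011), 275--342.

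\bibitem{Ivanov} N.~V.~Ivanov. {\it Fifteen problems about the mapping class groups}. Proc. Sympos. Pure Math. {\bf 74},
Amer. Math. Soc. (2006), 71--80.

\bibitem{Kent} A.~Kent. {\it Congruence kernels around affine curves}. J. Reine Angew. Math. {\bf 713} (2016), 1--20;
arXiv:1109.1267.

\bibitem{Klukowski} A.~Klukowski. {\it Congruence subgroup property for nilpotent groups and subsurface subgroups of mapping
class groups}. arXiv:2411.06867.

\bibitem{L1} E.~Looijenga. {\it Prym representations of mapping class groups}. Geom. Dedicata {\bf 64} (1997), 69--83.

\bibitem{L2} E.~Looijenga. {\it Arithmetic representations of mapping class groups}. arXiv:2108.12791.

\bibitem{Matsumoto} M.~Matsumoto. {\it Galois representations on profinite braid groups on curves}.
J. Reine Angew. Math. {\bf 474} (1996), 169--219.

\bibitem{Nakamura} H.~Nakamura. {\it Galois rigidity of pure sphere braid groups and profinite calculus}.
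J. Math. Sci. Univ. Tokyo {\bf 1} (1994), 71--136.

\bibitem{OpenAI} OpenAI. {\it A torsion-free hyperbolic group that is not residually finite}. Preprint (2026),
github.com/openai/math.

\bibitem{PlR} V.~Platonov, A.~Rapinchuk. {\it Algebraic groups and number theory}. Academic Press (1994).

\bibitem{PRag} G.~Prasad, M.~S.~Raghunathan. {\it On the congruence subgroup problem: determination of the ``metaplectic
kernel''}. Invent. Math. {\bf 71} (1983), 21--42.

\bibitem{PRap} G.~Prasad, A.~S.~Rapinchuk. {\it Computation of the metaplectic kernel}. Publ. Math. IH\'ES {\bf 84} (1996),
91--187.

\bibitem{Rag} M.~S.~Raghunathan. {\it On the congruence subgroup problem}. I, Publ. Math. IH\'ES {\bf 46} (1976), 107--161;
II, Invent. Math. {\bf 85} (1986), 73--117.

\bibitem{Scharlau} W.~Scharlau. {\it Quadratic and Hermitian forms}. Grundlehren {\bf 270}, Springer (1985).

\bibitem{Serre} J.-P.~Serre. {\it Groupes de congruence}. S\'eminaire Bourbaki, expos\'e {\bf 330} (1966/67).

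\bibitem{Wilton} H.~Wilton, with A.~Sisto. {\it The congruence subgroup property for mapping class groups and the residual
finiteness of hyperbolic groups}. arXiv:2410.00556.

\end{thebibliography}

\end{document}
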